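\documentclass[11pt]{amsart}
\usepackage{mathtools,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pres}[2]{\left\langle\,#1\,\big|\,#2\,\right\rangle}
\newcommand{\ncl}[1]{\langle\langle #1\rangle\rangle}

\title{Kuhrman's Homotopy 4-Spheres Are Standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

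\begin{document}

\begin{abstract}
Kuhrman showed that the branched double cover of the roll-spin of each Montesinos knot $K(2,3,|6s+1|)$ is a homotopy 4-sphere, and asked whether these manifolds are standard. We prove that all of them are diffeomorphic to $S^4$. We also show that, apart from the single knot $K(2,5,7)$, no other Montesinos knot gives a homotopy sphere in this way. As a consequence of the first result, every odd positive integer is the real Seiberg-Witten degree of an involution of the standard 4-sphere.
\end{abstract}
\maketitle

\section{Introduction}

Knotted 2-spheres have supplied candidates for exotic 4-spheres since the work of Gluck \cite{gluck} and Cappell-Shaneson \cite{cappell-shaneson}. One way to produce a candidate is to take a cyclic cover of $S^4$ branched over a 2-knot. For twist-spun knots, the homotopy spheres obtained in this way carry circle actions, and are standard by work of Pao \cite{pao}. Plotnick \cite{plotnick} studied the branched covers of Litherland's twist-roll-spun knots $\tau^m\rho^nK$ \cite{litherland}. Once rolling is allowed, the evident circle action exists only on the complement of a pair of spheres, and Pao's argument no longer applies.

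Gauge theory has recently drawn attention to these covers. Miyazawa \cite{miyazawa} used real Seiberg-Witten theory to assign an odd positive integer $|\deg(S)|$ to a 2-knot $S$. It is an invariant of the covering involution of the branched double cover $\Sigma_2(S^4,S)$. He showed that for the roll-spin $S=\rho P(-2,3,7)$, the cover is a homotopy sphere and the degree is 3. Summing copies of this knot with an unknotted projective plane $P$ gave the first exotic embeddings of $\RP^2$ in $S^4$. Kuhrman \cite{kuhrman} extended the construction to the Montesinos knots
\[
K_s=K(2,3,|6s+1|),\qquad s\in\Z,
\]
whose branched double covers are the Brieskorn spheres $\Sigma(2,3,|6s+1|)$. Here $K_1=P(-2,3,7)$. He obtained an infinite family of homotopy spheres $\Sigma_2(S^4,\rho K_s)$, whose involutions realize all odd degrees.

The problem behind \cite{kuhrman} is whether such branched covers can be exotic, and its first open question is whether the members of this family are standard. The closest earlier results concern $s=1$. Hughes, Kim, and Miller \cite{hughes-kim-miller} proved that Miyazawa's sphere becomes standard after a connect-sum with $\pm\CP^2$, and Kuhrman showed that it is a Gluck twist on $S^4$. Both arguments rest on a lens space surgery on $P(-2,3,7)$, which the other hyperbolic knots $K_s$ lack. Working with a Cappell-Shaneson knot instead, Kang, Park, and Taniguchi \cite{kpt-diffeo} found an involution of degree 3 on the standard $S^4$, and proved that it is an exotic diffeomorphism.

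We settle the question for the whole family, and for all Montesinos knots but one. Knots are considered up to mirror image throughout.

\begin{theorem}\label{thm:standard}
For every $s\in\Z$, the manifold $\Sigma_2(S^4,\rho K_s)$ is diffeomorphic to $S^4$.
\end{theorem}

\begin{theorem}\label{thm:montesinos}
Let $K$ be a Montesinos knot, with any number of tangles, other than $K(2,5,7)$. The following are equivalent.
\begin{enumerate}
\item The $\RP^2$-knot $\rho K\#P$ is topologically unknotted.
\item The cover $\Sigma_2(S^4,\rho K)$ is a homotopy sphere.
\item The cover $\Sigma_2(S^4,\rho K)$ is diffeomorphic to $S^4$.
\item $K=K_s$ for some $s\in\Z$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:involutions}
For every odd $d>1$, the standard $S^4$ has a smooth involution of degree $d$ whose fixed set is a 2-sphere and whose quotient is $S^4$. It preserves no metric of positive scalar curvature. If $d\equiv\pm3\pmod 8$, it is topologically but not smoothly isotopic to the identity.
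\end{theorem}

Theorem \ref{thm:standard} answers Question 1 of \cite{kuhrman}. It also gives affirmative answers to Questions 2 and 3 there, which ask whether the associated homotopy $\CP^2$s are standard and whether the spheres are Gluck twists. Kuhrman reports a computer calculation that $K(2,5,7)$ satisfies (1), and wonders whether it belongs to a larger family of Montesinos examples. Theorem \ref{thm:montesinos} shows that it does not. We do not decide whether its homotopy sphere is standard.

Theorem \ref{thm:standard} comes from a statement about surgery on loops. For a homology 3-sphere $Y$ and $g\in\pi_1(Y)$, let $\Sigma(Y,g)$ be the result of surgery on a section of $Y\times S^1\to S^1$ whose projection to $Y$ represents $g$. The framing is specified in Subsection \ref{section:spin}.

\begin{theorem}\label{thm:trefoil}
Let $Y$ be a homology sphere obtained by Dehn surgery on a trefoil. Write the trefoil group as $\pres{x,y}{xyx=yxy}$, where $x$ and $y$ are meridians. Then, for every element $w$ of this group,
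\[
\Sigma\big(Y,\;x^2\,w(xy)^{-1}w^{-1}\big)\cong S^4 .
\]
\end{theorem}

The strategy is the one Gompf \cite{gompf} used for Cappell-Shaneson spheres: we find an embedded disk which shows that a torus surgery relating members of the family does not change the manifold. His disk is a vanishing cycle. Ours has framing zero, and is used as in the work of Montesinos \cite{montesinos} and Iwase \cite{iwase} on tori in $S^4$. The new point is the source of the disk. The surgery loop can be placed on the boundary of an embedded cable space, which the surgery turns into a punctured solid torus, and we take a meridian disk of that solid torus. This allows us to change $s$ by 2 while keeping $w$ fixed, until $Y$ becomes $S^3$ or the Poincar\'e sphere.

Section \ref{section:covers} describes the branched covers as surgeries and identifies the framing. In Section \ref{section:groups}, we compute the homotopy class of the surgery loop for Montesinos knots, and rule out the knots that do not appear in Theorem \ref{thm:montesinos}. Section \ref{section:standard} constructs the disk and proves the four theorems. Section \ref{section:questions} lists what remains open.

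\section{Branched Double Covers as Surgeries on Loops}\label{section:covers}

\subsection{Spin Framings}\label{section:spin}
All manifolds are smooth and orientable, and diffeomorphisms need not preserve orientation. An embedded loop in a spin 4-manifold has two homotopy classes of normal framings. Each induces a spin structure on the loop. We call the one inducing the bounding structure the \emph{spin framing}, and surgery with this framing \emph{spin surgery}. Homotopic loops in the interior of a 4-manifold are isotopic. Hence, up to diffeomorphism rel boundary, the result of spin surgery depends only on the free homotopy class of the loop.

Let $M$ be a 3-manifold. A spin structure on $M$ pulls back to one on $M\times S^1$, which we call a \emph{product} spin structure. It is non-bounding on the circles $\{\mathrm{pt}\}\times S^1$ with their product framing. We write $\theta$ for the class of these circles, both in $\pi_1$ and in $H_1$.

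For a torus $T\subseteq M$, we identify $T\times S^1$ with $\R^2/\Z^2\times\R/\Z$. A linear circle in $T\times S^1$ has a translation-invariant normal framing. Together with the normal direction of $T\times S^1$, this gives its \emph{linear framing}.

\begin{lemma}\label{lem:linear}
Suppose that an essential simple closed curve $\lambda\subseteq T$ bounds a compact orientable surface in $M$ meeting $T$ transversely and only in $\lambda$. Then, for any product spin structure and any $j\in\Z$, the linear framing of a linear circle in the class $\pm\lambda+j\theta$ is the spin framing.
\end{lemma}
\begin{proof}
The spin structure on a collar of $T\times S^1$ differs from the one given by the translation-invariant trivialization by a class $\sigma\in H^1(T\times S^1;\Z/2)$. That trivialization induces the non-bounding structure on each linear circle. So the linear framing of a circle is its spin framing exactly when $\sigma$ is nonzero on it. We have $\sigma(\theta)=0$ by the definition of a product structure. We have $\sigma(\lambda)=1$ because $\lambda$, with its linear framing, bounds a surface with framed normal bundle, and this surface inherits a spin structure. Thus $\sigma(\pm\lambda+j\theta)=1$.
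\end{proof}

If $Y$ is a homology sphere, then $Y\times S^1$ has a unique product spin structure. For $g\in\pi_1(Y)$, we define $\Sigma(Y,g)$ to be the result of spin surgery on a loop in the class $g\theta$. It depends only on the conjugacy class of $g$, and reflecting $S^1$ shows that $\Sigma(Y,g)\cong\Sigma(Y,g^{-1})$. The next lemma is contained in \cite[Section 3]{kuhrman}.

\begin{lemma}\label{lem:weight}
The manifold $\Sigma(Y,g)$ is a homotopy sphere if and only if $g$ normally generates $\pi_1(Y)$.
\end{lemma}
\begin{proof}
The Euler characteristic is 2, so only the fundamental group is at issue. This group is obtained from $\pi_1(Y)$ by making $g$ central, so it surjects onto $\pi_1(Y)/\ncl g$. If the latter is trivial, then the group is generated by $g$. Being perfect, it is then trivial.
\end{proof}

\subsection{Roll-Spun Knots}
Let $K\subseteq S^3$ be a knot, let $Y=\Sigma_2(S^3,K)$, and let $\tilde K\subseteq Y$ be the fixed knot of the covering involution. Write $g_K\in\pi_1(Y)$ for its class, which is well defined up to conjugation and inversion. Identify a tubular neighborhood of $\tilde K$ with $\tilde K\times D^2$ using a lift $\tilde\lambda$ of the Seifert longitude of $K$.

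We use the following description of $\Sigma_2(S^4,\rho K)$, from \cite[Subsections 2.2 and 2.3]{kuhrman}. Let $\phi_t$, $t\in[0,1]$, be an isotopy of $Y$ supported near $\tilde K$ which rotates $\tilde K\times D^2$ once in the first factor. Then $\phi_1$ fixes a small ball $B^3$ centered on $\tilde K$, and
\begin{equation}\label{eq:cover}
\Sigma_2(S^4,\rho K)\cong\big((Y\setminus\operatorname{int}B^3)\,\tilde\times_{\phi_1}S^1\big)\cup\big(S^2\times D^2\big),
\end{equation}
where the gluing map is the identity of $S^2\times S^1$. In particular, the first homology of the cover is $H_1(Y)$.

\begin{proposition}\label{prop:cover}
If $Y$ is a homology sphere, then $\Sigma_2(S^4,\rho K)\cong\Sigma(Y,g_K)$.
\end{proposition}
\begin{proof}
The isotopy identifies the mapping torus of $\phi_1$ with $Y\times S^1$. It exhibits \eqref{eq:cover} as surgery on a diagonal circle of $\tilde K\times\{0\}\times S^1$, with a framing that is constant in the coordinates $\tilde K\times D^2\times S^1$. Push this circle along a radius of $D^2$ into $\tilde K\times\partial D^2\times S^1$. It becomes a linear circle in the class $\pm\tilde\lambda+\theta$, with its linear framing. The curve $\tilde\lambda$ bounds a lift of a Seifert surface for $K$, so this is the spin framing by Lemma \ref{lem:linear}.
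\end{proof}

\subsection{Circle Actions}
We need one recognition theorem: \emph{a homotopy 4-sphere with a nontrivial smooth circle action is diffeomorphic to $S^4$.} This is due to Fintushel \cite{fintushel-spheres,fintushel} and Pao \cite{pao}, given the 3-dimensional Poincar\'e conjecture \cite{morgan-tian}. It has the following standard consequence.

\begin{lemma}\label{lem:base}
If $Y$ is $S^3$ or $\Sigma(2,3,5)$, and $g$ normally generates $\pi_1(Y)$, then $\Sigma(Y,g)\cong S^4$.
\end{lemma}
\begin{proof}
Both surgeries on $\{\mathrm{pt}\}\times S^1\subseteq S^3\times S^1$ give $S^4$, so let $Y=\Sigma(2,3,5)$. The three exceptional fibers generate the preimages in $\pi_1(Y)$ of cyclic subgroups of $A_5$ of orders 2, 3, and 5. Every element of $A_5$ is conjugate into one of these subgroups. Hence $g$ is conjugate to $u^k$ for some exceptional fiber $u$ and some $k\in\Z$.

The Seifert action on $Y$ and rotation of $S^1$ give an effective $T^2$-action on $Y\times S^1$, with $u\times S^1$ as an orbit. A linear circle in $u\times S^1$ representing $u^k\theta$ is an orbit of a circle subgroup. Its slice representation has image in some $\SO(2)\subseteq\SO(3)$. So it has a neighborhood $S^1\times D^3$ on which the circle acts by rotating $S^1$ with some weight $i\neq0$ and $D^3$ with some weight $j$. Passing to the other framing replaces $j$ by $j+i$. For either framing, the action on $S^1\times S^2$ extends linearly over $D^2\times S^2$. Thus $\Sigma(Y,g)$ has a nontrivial circle action, and it is a homotopy sphere by Lemma \ref{lem:weight}.
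\end{proof}

\section{The Fixed Knot of a Montesinos Involution}\label{section:groups}

\subsection{Polygon Groups}\label{section:polygon}
Let $K$ be a Montesinos knot whose branched double cover $Y$ is a homology sphere. Then $Y$ is Seifert fibered over $S^2$, with pairwise coprime multiplicities $\alpha_1,\dots,\alpha_n\geq2$. The covering involution $\iota$ takes fibers to fibers and reverses their orientation. On the base, it induces the reflection in a circle through all of the cone points; see \cite[Chapter 12]{burde-zieschang}. If $n\leq2$, then $K$ is the unknot $K_0$. If the multiplicities are $2,3,5$, then $K$ is the torus knot $K_{-1}=T(3,5)$. We exclude these two knots for the rest of the section.

The quotient of the base by the reflection is then a hyperbolic polygon. Label its sides cyclically $S_0,S_1,\dots,S_n=S_0$, so that $S_{i-1}$ and $S_i$ meet at a vertex $v_i$ with angle $\pi/\alpha_i$. We choose the labels so that $\alpha_1,\dots,\alpha_{n-1}$ are odd. Let $L$ be the perimeter, let $\ell_i\subseteq\mathbb H^2$ be the line containing $S_i$, and let $R_i$ be the reflection in $\ell_i$. The rotations $c_i=R_{i-1}R_i$ generate the orbifold group of the base,
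\[
\Delta=\pres{c_1,\dots,c_n}{c_i^{\alpha_i}=c_1\cdots c_n=1}\cong\pi_1(Y)/\langle h\rangle .
\]
Here $h$ is the class of a regular fiber, which is central and of infinite order. For odd $\alpha_i$, put $C_i=c_i^{(\alpha_i+1)/2}$, so that $C_i^2=c_i$.

Choose a basepoint on $\tilde K$ lying over the interior of $S_0$. Then $\iota_*$ fixes $g_K$, inverts $h$, and induces conjugation by $R_0$ on $\Delta$. Let $\bar g_K\in\Delta$ be the image of $g_K$. We find it by following a line of the tiling, as in \cite[Lemma 4.1]{kuhrman}. Our convention is $[u,v]=uvu^{-1}v^{-1}$.

\begin{lemma}\label{lem:word}
Up to inversion,
\[
\bar g_K=\begin{dcases}
(C_1\cdots C_n)^2,&\alpha_n\text{ odd},\\
\big[C_1\cdots C_{n-1},\,c_n^{\alpha_n/2}\big],&\alpha_n\text{ even}.
\end{dcases}
\]
\end{lemma}
\begin{proof}
The universal cover of $Y$ is fibered by lines over $\mathbb H^2$. The lift of $\iota$ fixing the basepoint covers $R_0$. It reverses each fiber over $\ell_0$, so it has exactly one fixed point in each. Its fixed set is therefore a line projecting homeomorphically to $\ell_0$. This line is the universal cover of $\tilde K$, and so $\bar g_K$ is a translation along $\ell_0$. In $Y$, each regular fiber preserved by $\iota$ contains exactly two points of $\tilde K$. A fundamental segment for $\bar g_K$ thus consists of two copies of each side of the polygon, and the translation length is $2L$.

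Suppose $\alpha_i$ is odd. Since $R_i$ inverts $C_i$, we have $C_iR_iC_i^{-1}=c_iR_i=R_{i-1}$. So $C_i$ fixes $v_i$ and carries $\ell_i$ to $\ell_{i-1}$. Distinct sides of the polygon are inequivalent under $\Delta$, so $C_iS_i$ is the edge of the tiling which continues $S_{i-1}$ past $v_i$. By induction,
\[
S_0,\quad C_1S_1,\quad C_1C_2S_2,\quad\dots,\quad C_1\cdots C_{n-1}S_{n-1}
\]
are consecutive edges of $\ell_0$. They form a segment of length $L$ from $v_n$ to $C_1\cdots C_{n-1}v_n$.

If $\alpha_n$ is odd, the next edge is $C_1\cdots C_nS_0$, traversed in the same direction as $S_0$. So $C_1\cdots C_n$ translates $\ell_0$ by $L$. If $\alpha_n$ is even, then $c_n^{\alpha_n/2}$ is the half-turn about $v_n$. The stated commutator is then the product of the half-turns about the two ends of the segment, and it translates $\ell_0$ by $2L$.
\end{proof}

\begin{remark}
For $(\alpha_1,\alpha_2,\alpha_3)=(q,r,2)$, the word printed in \cite[Lemma 4.1]{kuhrman} has $C_2C_1$ where ours has $C_1C_2$. The order matters. For $(q,r)=(3,7)$, the element $[C_2C_1,c_3]$ has trace of absolute value about $2.80$, whereas $[C_1C_2,c_3]$ has trace of absolute value $2\cosh L\approx4.49$. The conclusion of \cite[Theorem 1]{kuhrman} is unaffected. We do not use it, and it follows from Theorem \ref{thm:standard}.
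\end{remark}

\subsection{The Knots $K_s$}\label{section:trefoil}
Let $N$ be the trefoil exterior, which is the Seifert manifold over the disk with multiplicities 2 and 3. We write
\[
\pi_1(N)=\pres{a,b}{a^2=b^3}=\pres{x,y}{xyx=yxy},\qquad a=xyx,\quad b=xy.
\]
The exceptional fibers are $a$ and $b$, and the regular fiber is $h=a^2=b^3$. The meridian and longitude are $\mu=x=b^{-1}a$ and $\lambda=hx^{-6}$. The homology spheres obtained by filling $N$ are the fillings $Y_s$ along the slopes $\mu-s\lambda$. Since $h=6\mu+\lambda$ in $H_1(\partial N)$, we have $Y_s\cong\Sigma(2,3,|6s+1|)$. In particular, $Y_0\cong S^3$ and $Y_{-1}\cong\Sigma(2,3,5)$.

\begin{proposition}\label{prop:factor}
Let $s\neq0,-1$. There is an identification $\Sigma_2(S^3,K_s)\cong Y_s$ under which $g_{K_s}$ or its inverse is conjugate to $x^2\,wb^{-1}w^{-1}$ for some $w\in\pi_1(N)$.
\end{proposition}
\begin{proof}
Put $r=|6s+1|$ and $k=(r+1)/2$, and label the polygon so that $(\alpha_1,\alpha_2,\alpha_3)=(3,r,2)$. The exterior of the fiber of multiplicity $r$ is a copy of $N$. Orienting $h$ suitably, we can choose lifts $b$ of $c_1$ and $a$ of $c_3$ with $a^2=b^3=h$. Then $x=b^{-1}a$ is a peripheral lift of $c_2$. This identifies the branched cover with $Y_s$.

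The element $u=b^{-1}x^k$ lifts $C_1C_2$. By Lemma \ref{lem:word}, after inverting $g_{K_s}$ if necessary,
\[
g_{K_s}=a'a^{-1}h^j,\qquad a'=uau^{-1},
\]
for some $j\in\Z$. We claim that $j=0$. The images of $a$ and $a'$ in $\Delta$ are half-turns about points of $\ell_0$, so they commute with $R_0$. Hence $\iota_*(a)=ah^i$ for some $i$. Squaring gives $h^{-1}=h^{1+2i}$, so $\iota_*(a)=ah^{-1}$. In the same way, $\iota_*(a')=a'h^{-1}$. Thus $\iota_*$ fixes $a'a^{-1}$. It also fixes $g_{K_s}$ and inverts $h$, which proves the claim.

The braid relation gives $bab^{-1}=xy^2$. Writing $\sim$ for conjugacy, we compute
\begin{align*}
g_{K_s}=b^{-1}x^kax^{-k}ba^{-1}
&\sim x^kax^{-k}\,(bab^{-1})^{-1}
=x^kax^{-k}y^{-2}x^{-1}\\
&\sim x^{k-1}(ax^{-1})x^{1-k}y^{-2}
=x^{k-1}bx^{1-k}y^{-2}.
\end{align*}
So $g_{K_s}^{-1}\sim y^2\,x^{k-1}b^{-1}x^{1-k}$. Since $aya^{-1}=x$, we may take $w=ax^{k-1}$.
\end{proof}

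\subsection{The Other Montesinos Knots}
The remaining knots lead to Coxeter's groups \cite{coxeter}
\[
(2,q,r;2)=\pres{u,v}{u^2=v^q=(uv)^r=[u,v]^2=1}.
\]
We use the known fact that $(2,q,r;2)$ \emph{is infinite when $q=5$ and $r\geq11$, and when $7\leq q\leq r$}. This is part of the determination of the finite groups in Coxeter's family $(l,m,n;p)$; see \cite{holt-plesken,edjvet} and the summary in \cite{havas-holt}.

\begin{proposition}\label{prop:others}
Let $K$ be as in Subsection \ref{section:polygon}. If the group $G=\Delta/\ncl{\bar g_K}$ is trivial, then $n=3$ and the multiplicities are $2,3,r$ or $2,5,7$.
\end{proposition}
\begin{proof}
First suppose that all $\alpha_i$ are odd. Setting $C_i=1$ for $i>3$ gives a surjection from $G$ to
\[
\pres{A,B,C}{A^{\alpha_1}=B^{\alpha_2}=C^{\alpha_3}=A^2B^2C^2=(ABC)^2=1}.
\]
We construct a nontrivial representation of this group in $\PSL(2,\C)$. The numbers $t_i=2\cos(\pi/\alpha_i)$, $i=1,2,3$, lie in $[1,2)$, so they are the side lengths of a Euclidean triangle. If $\varphi_i$ are the opposite angles, then $t_i=2\kappa\sin\varphi_i$, where $\kappa$ is the circumradius. Let
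\[
E=\begin{pmatrix}i\kappa&1\\ \kappa^2-1&-i\kappa\end{pmatrix},\quad
U=\begin{pmatrix}e^{i\varphi_3}&0\\0&e^{-i\varphi_3}\end{pmatrix},\quad
V=\begin{pmatrix}e^{i\varphi_1}&0\\0&e^{-i\varphi_1}\end{pmatrix},
\]
and set $A=EV^{-1}$, $B=VE^{-1}U$, and $C=U^{-1}E$. Their traces are $t_1$, $2\kappa\sin(\varphi_1+\varphi_3)=t_2$, and $t_3$, so they have the required orders in $\PSL(2,\C)$. Moreover, $AB=U$, $BC=V$, and $ABC=E$. Since $U$ and $V$ commute,
\[
A^2B^2C^2=AUVC=(AV)(UC)=E^2=-I .
\]
All of the relations hold, so $G\neq1$.

Now suppose that $\alpha_n$ is even. Setting $c_n^{\alpha_n/2}=1$ kills $\bar g_K$. So $G$ surjects onto the orbifold group of $S^2(\alpha_1,\dots,\alpha_{n-1},\alpha_n/2)$, which is nontrivial if there are at least three cone points. We may therefore assume that the multiplicities are $(q,r,2)$, with $q<r$ odd and coprime.

In $(2,q,r;2)$, put $B=v^{-1}$ and $C=vu$, so that $B^q=C^r=1$ and $BC=u$. The relation $[u,v]^2=1$ says that the involutions $u$ and $v^{-1}uv$ commute. Their product $v^{-1}uvu$ equals $B^2C^2$. Hence $B^2C^2$ has square 1 and commutes with $BC$. It follows that $c_1\mapsto B^2$, $c_2\mapsto C^2$ defines a homomorphism on $\Delta$. It sends $C_1$ to $B$ and $C_2$ to $C$, so it is onto and kills $\bar g_K=[C_1C_2,c_3]$. Thus $G$ surjects onto $(2,q,r;2)$.

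By the fact quoted above, it remains only to exclude $(q,r)=(5,9)$. Over the algebraic closure of $\mathbb F_{19}$, choose $u,v\in\SL(2)$ with $\tr u=0$, $\tr v=4$, and $\tr uv=9$. Then $v$ has order 5, since $4^2+4-1=0$. The eigenvalues of $uv$ are 4 and 5, which have order 9. Finally, $\tr[u,v]=4^2+9^2-2=0$. This gives a nontrivial projective representation of $(2,5,9;2)$.
\end{proof}

\section{Standardization of the Homotopy Spheres}\label{section:standard}

Fix $w\in\pi_1(N)$, and put
\[
g=x^2\,wb^{-1}w^{-1},\qquad Z=N\times S^1 .
\]
The element $g$ is null-homologous in $N$. The two product spin structures on $Z$ differ by a class pulled back from $H^1(N;\Z/2)$, so they give the same spin framing to a loop in the class $g\theta$. Let $W$ be the result of spin surgery on this loop. Its boundary is the 3-torus $\partial Z$, whose first homology has basis $\mu,\lambda,\theta$.

For a primitive class $f\in H_1(\partial W)$, let $W(f)$ be the result of gluing $T^2\times D^2$ to $W$ so that $\{\mathrm{pt}\}\times\partial D^2$ represents $f$. Its diffeomorphism type depends only on $f$. The product spin structure of $Y_s\times S^1$ restricts to a product spin structure on $Z$, so
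\begin{equation}\label{eq:filling}
\Sigma(Y_s,g)\cong W(\mu-s\lambda)\qquad\text{for all }s\in\Z.
\end{equation}

\subsection{An Embedded Cable Space}
Let $\delta$ be a linear circle in $\partial W$. A \emph{framed disk} for $\delta$ is a properly embedded disk in $W$ with boundary $\delta$, over whose normal bundle the translation-invariant framing of $\delta$ in $\partial W$ extends.

\begin{proposition}\label{prop:disk}
A linear circle in the class $\delta=3\theta-\lambda$ bounds a framed disk in $W$.
\end{proposition}
\begin{proof}
Put $\eta=2\mu+\theta$. Then $\mu,\eta,h$ is a basis of $H_1(\partial Z)$, and $\delta=3\eta-h$. In $\pi_1(Z)$, the class of the surgery loop is $g\theta=\eta\cdot wb^{-1}w^{-1}$.

\emph{Step 1: the cable space.} Let the circle act on $Z$ by the Seifert action on $N$, so that regular orbits represent $h$. The orbit space is a 3-orbifold $O=D^2(2,3)\times S^1$. It is a solid torus with two circles of cone points, of orders 2 and 3. Let $T_0\subseteq\partial Z$ be the linear 2-torus through the basepoint spanned by $\eta$ and $h$. It is the preimage of a simple closed curve $\bar\eta\subseteq\partial O$.

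Choose an arc in $Z$ from the basepoint to an orbit of multiplicity 3, so that this orbit, based by the arc, represents $wbw^{-1}$. Since $O$ is 3-dimensional, we may perturb the arc so that it projects to an embedded arc whose interior misses $\partial O$ and the cone circles. Thicken the union of $\bar\eta$ and the projected arc to an embedded surface $S\subseteq O$ made of three pieces: a short collar on $\bar\eta$ transverse to $\partial O$, a thin band along the arc, and a small disk transverse to the cone circle. Then $S$ is an annulus with one cone point, of order 3.

Let $Q\subseteq Z$ be the preimage of $S$. It is an embedded orientable 3-manifold, Seifert fibered over $S$. Its boundary consists of $T_0$ and a torus $T_1$ in the interior of $Z$, and
\[
\pi_1(Q)=\pres{\eta,\beta,h}{h\text{ central},\ \beta^3=h},
\]
where the exceptional fiber $\beta$ maps to $wbw^{-1}\in\pi_1(Z)$.

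The cone point has order 3, so the boundary of the small disk represents the image of $\beta$ or of $\beta^{-1}$ in the orbifold group of $S$. The inner boundary of $S$ therefore represents the image of $\eta\beta^{\pm1}$. A half twist in the band changes the sign, and we choose the band so that the sign is negative. Some section $\gamma\subseteq T_1$ over the inner boundary then represents exactly $\eta\beta^{-1}$, because a section can be changed by any power of $h$. In $Z$, the loop $\gamma$ represents $g\theta$.

\emph{Step 2: filling the cable space.} Let $\widehat Q$ be the Dehn filling of $Q$ along $\gamma$. Since $\gamma$ meets each fiber of $T_1$ once, the Seifert fibration extends with no new exceptional fiber. So $\widehat Q$ fibers over a disk with one cone point, and is a solid torus. In its fundamental group we have $\eta=\beta$ and $h=\eta^3$. Its meridian is therefore $3\eta-h=\delta$.

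\emph{Step 3: the framing.} Fix a product spin structure on $Z$. The normal bundle of $Q$ is trivial, so $Q$ inherits a spin structure. A simple closed curve on $\partial Q$ has a framing in $Z$, which we call its \emph{$Q$-framing}. It is given by the normal of the curve in $\partial Q$, the normal of $\partial Q$ in $Q$, and the normal of $Q$ in $Z$. The $Q$-framing of $\delta\subseteq T_0$ is its linear framing, which is the spin framing by Lemma \ref{lem:linear}.

The solid torus added in Step 2 is a neighborhood of a regular fiber of $\widehat Q$. A meridian disk of $\widehat Q$ transverse to the fibers meets it in three disks. What remains of the meridian disk is a planar surface in $Q$ bounded by $\delta$ and three parallel copies of $\gamma$. A compact spin surface has an even number of non-bounding boundary circles. The circle $\delta$ is bounding, and the three copies of $\gamma$ all have the same type, so they are bounding too. Hence the $Q$-framing of $\gamma$ is its spin framing.

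\emph{Step 4: the disk.} By Steps 1 and 3, we may construct $W$ by surgery on $\gamma$ with the $Q$-framing. With this framing, a tubular neighborhood $S^1\times D^3$ of $\gamma$ meets $Q$ in the product of $S^1$ with a half-disk. Let $Q'$ be the part of $Q$ outside this neighborhood. It is a copy of $Q$, and it meets $S^1\times S^2$ in $S^1\times J$, where $J$ is half of a great circle. The surgery glues in $D^2\times S^2$, so $W$ contains the 3-manifold
\[
Q'\cup(D^2\times J).
\]
This is $Q$ with a 2-handle attached along $\gamma$. In other words, it is the solid torus $\widehat Q$ with an open ball removed.

Choose a meridian disk $D$ of $\widehat Q$ which misses the ball and has linear boundary. Then $D$ is properly embedded in $W$, and $\partial D=\delta$. The normal of $D$ in $\widehat Q$ and the normal of the punctured $\widehat Q$ in $W$ trivialize the normal bundle of $D$. Along $\delta$, they are the normal of $\delta$ in $T_0$ and the normal of $T_0$ in $\partial W$. These are translation-invariant, so $D$ is a framed disk.
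\end{proof}

\subsection{Torus Surgeries}
A framed disk allows the square of a twist along its boundary to be extended over $W$. The argument is the one that shows that the square of a Gluck twist is trivial; compare \cite{montesinos,iwase}. We include a proof of the form we need.

\begin{lemma}\label{lem:twist}
Suppose that a linear circle $\delta\subseteq\partial W$ bounds a framed disk $D$. Let $\varphi\in H^1(\partial W;\Z)$ satisfy $\varphi(\delta)=0$. Then some diffeomorphism of $W$ acts on $H_1(\partial W)$ by
\[
f\longmapsto f+2\varphi(f)\,\delta .
\]
\end{lemma}
\begin{proof}
Choose a linear splitting $\partial W=S^1\times T^2$ with $\delta=S^1\times\{z_0\}$. Write $T^2=B^2\cup F$, where $B^2$ is a disk about $z_0$ and $F$ is a punctured torus. Since $D$ is framed, a regular neighborhood of $\partial W\cup D$ is
\[
W_0=\big(S^1\times T^2\times[0,1]\big)\cup_{S^1\times B^2\times\{1\}}\big(D^2\times B^2\big).
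\]
Its inner boundary is $(S^1\times F)\cup(D^2\times\partial F)=\partial(D^2\times F)$.

The class $2\varphi$ is represented by a map $u:T^2\to S^1$ which equals 1 near $B^2$. Define a diffeomorphism $\Phi$ of $W_0$ by $(\zeta,z,t)\mapsto(u(z)\zeta,z,t)$ on the first piece and by the identity on $D^2\times B^2$. It acts on $H_1(\partial W)$ as required. It suffices to show that $\Phi$ is isotopic to the identity on the inner boundary, since it then extends over a collar and by the identity over the rest of $W$.

On $\partial(D^2\times F)$, the map $\Phi$ rotates the $D^2$ coordinate by $u|_F$. Any homotopy of $u|_F$ changes it by an isotopy. View $F$ as a disk with two bands $[0,1]\times[-1,1]$ attached. After a homotopy, $u|_F$ equals 1 on the disk, and on each band it is a loop of even degree in the $[0,1]$ coordinate. The diffeomorphism is now supported on two copies of
\[
[0,1]\times\partial\big(D^2\times[-1,1]\big)\cong[0,1]\times S^2 .
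\]
On each, it is given by a loop of even degree in $\SO(2)\subseteq\SO(3)$. Such a loop is null-homotopic in $\SO(3)$, which gives the isotopy.
\end{proof}

\begin{corollary}\label{cor:periodic}
For every $s\in\Z$, we have $\Sigma(Y_s,g)\cong\Sigma(Y_{s+2},g)$.
\end{corollary}
\begin{proof}
Let $\varphi(\mu)=1$ and $\varphi(\lambda)=\varphi(\theta)=0$. Proposition \ref{prop:disk} and Lemma \ref{lem:twist} give a diffeomorphism of $W$ which fixes the classes $\lambda$ and $\theta$, and sends $\mu$ to $\mu-2\lambda+6\theta$.

Next, let $\psi:N\to S^1$ have degree 1 on $\mu$, and consider the diffeomorphism $(z,\zeta)\mapsto(z,\psi(z)^{-6}\zeta)$ of $Z$. It preserves the class $g\theta$, because $g$ is null-homologous in $N$. It commutes with rotation of $S^1$, so it takes product spin structures to product spin structures. After an isotopy in the interior, it therefore preserves the framed surgery loop. It thus induces a diffeomorphism of $W$ which fixes $\lambda$ and $\theta$, and sends $\mu$ to $\mu-6\theta$.

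The composite of these two diffeomorphisms sends $\mu-s\lambda$ to $\mu-(s+2)\lambda$. Now apply \eqref{eq:filling}.
\end{proof}

\subsection{Proofs of the Theorems}

\begin{proof}[Proof of Theorem \ref{thm:trefoil}]
We have $Y=Y_s$ for some $s$. By Corollary \ref{cor:periodic}, we may assume that $s=0$ or $s=-1$, so that $Y$ is $S^3$ or $\Sigma(2,3,5)$. In $\pi_1(Y_s)/\ncl g$ we have $x^2=wbw^{-1}$. Cubing gives $x^6=h$, so $\lambda=1$. Then $x=\lambda^s=1$, and the quotient is trivial. Thus $g$ normally generates $\pi_1(Y_s)$, and Lemma \ref{lem:base} shows that $\Sigma(Y_s,g)\cong S^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:standard}]
For $s\neq0,-1$, combine Propositions \ref{prop:cover} and \ref{prop:factor} with Theorem \ref{thm:trefoil}. The knot $K_0$ and its roll-spin are unknotted. For $K_{-1}=T(3,5)$, the roll-spin is a $\pm15$-twist spin \cite{litherland}. The branched double cover of an odd twist spin is $S^4$; see \cite{pao}, or the proof of \cite[Proposition 3.5]{kuhrman}.
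\end{proof}

\begin{remark}
The element $w$ of Proposition \ref{prop:factor} depends on $s$, and we hold it fixed while $s$ varies. So the intermediate manifolds need not be presented as branched covers of roll-spun knots, and this is why we prove Theorem \ref{thm:trefoil} for all $w$. The covering involution is not carried along.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:montesinos}]
The equivalence of (1) and (2) holds for every 2-knot \cite[Proposition 3.7]{kuhrman}. Theorem \ref{thm:standard} says that (4) implies (3), and (3) clearly implies (2). Assume (2). Then $Y=\Sigma_2(S^3,K)$ is a homology sphere, and $g_K$ normally generates $\pi_1(Y)$ by Proposition \ref{prop:cover} and Lemma \ref{lem:weight}. Unless $K$ is $K_0$ or $K_{-1}$, Proposition \ref{prop:others} applies. Since $K\neq K(2,5,7)$, it shows that $K=K(2,3,r)$ with $r$ coprime to 6. Every such $r$ equals $|6s+1|$ for some $s$.
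\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:involutions}]
By Theorem \ref{thm:standard}, the covering involution of $\Sigma_2(S^4,\rho K_s)$ acts on the standard $S^4$. By Miyazawa's formula for roll-spun knots \cite{miyazawa} and the computation of \cite{kpt-cables}, as recorded in \cite[Subsection 4.2]{kuhrman},
\[
|\deg(\rho K_s)|=\begin{dcases}
4j-1,&|6s+1|=12j-5\text{ or }12j-1,\\
4j+1,&|6s+1|=12j+1\text{ or }12j+5.
\end{dcases}
\]
So every odd $d>1$ occurs. An involution preserving a metric of positive scalar curvature has degree 1 \cite{miyazawa}. By \cite[Theorem 1.6]{kpt-diffeo}, the Lin-Mukherjee homomorphism $\pi_0\mathrm{Diff}^+(S^4)\to\Z/2$ takes the value $(d^2-1)/8$ on a covering involution of degree $d$. This is nonzero when $d\equiv\pm3\pmod8$. On the other hand, every orientation-preserving diffeomorphism of $S^4$ is topologically isotopic to the identity, by the Alexander trick.
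\end{proof}

\begin{remark}
Branched double covers commute with connect-sum, and adding 4 twists does not change the cover of a twist-roll-spun knot \cite{hughes-kim-miller}. So if $S$ is any connect-sum of knots $\tau^{4k}\rho K_s$, then $\Sigma_2(S^4,S)\cong S^4$ and $\Sigma_2(S^4,S\#P)\cong\pm\CP^2$.
\end{remark}

\section{Remaining Questions}\label{section:questions}

Our results do not decide whether every homotopy sphere of the form $\Sigma_2(S^4,\rho K)$ is standard. Among Montesinos knots, one case is left. The proof for $K_s$ depends on the factorization in Proposition \ref{prop:factor}, and we know of no analogue for $K(2,5,7)$.
\begin{question}
Is $\Sigma_2(S^4,\rho K(2,5,7))$ diffeomorphic to $S^4$?
\end{question}

Step 3 of Proposition \ref{prop:disk} works for only one of the two framings of the loop. It is the framing of the roll-spin, for which Miyazawa's invariant is interesting. By \cite[Theorem 4]{kuhrman}, the other framing gives the cover of $\tau^2\rho K_s$, which is therefore a Gluck twist on $S^4$.
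\begin{question}
Does Theorem \ref{thm:trefoil} hold for the other framing?
\end{question}

Lastly, the cable space in our argument is a union of Seifert fibers, and it is not clear what should replace it when $Y$ is hyperbolic.
\begin{question}
Is $\Sigma(Y,g)$ diffeomorphic to $S^4$ for every homology sphere $Y$ and every normal generator $g$ of $\pi_1(Y)$?
\end{question}

\end{document}
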